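\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\def\pr{{\mathbb P}}
\def\ex{{\mathbb E}}
\def\G{{\mathcal G}}
\def\HH{{\mathcal H}}
\def\T{{\mathcal T}}
\def\C{{\mathcal C}}
\def\bd{{\bf d}}
\def\eps{\epsilon}
\def\la{\lambda}
\title{The orders of the first $k$-regular subgraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Stop the random graph process on $n$ vertices when it first contains a $k$-regular subgraph. For large fixed $k$, we determine how many vertices of the $k$-core such a subgraph can omit. Asymptotically almost surely, the largest $k$-regular subgraph omits $(1+o_k(1))\sigma_kn$ vertices, where $\sigma_k=k^{-(1+o_k(1))k}$ is an explicit Poisson tail probability, and the smallest omits $(4+o_k(1))n\log k/k$ vertices. Apart from the error terms at the two ends, every number in between occurs, subject only to parity. The constant $4$ is also correct for the smallest subgraph of minimum degree $k$. The proof shows as well that the process stops at the step at which the $k$-core appears.
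\end{abstract}

\noindent AMS 2020 Mathematics subject classification: 05C80, 05C70

\section{Introduction}

Let $(G_m)$ be the random graph process on $[n]$, in which edges are inserted one at a time in uniformly random order, and let $\G(n,p)$ be the binomial random graph. Fix $k\ge3$. Write $\tau_k$ for the first $m$ at which $G_m$ has a non-empty $k$-core, and $m_k$ for the first $m$ at which it has a $k$-regular subgraph. Clearly $\tau_k\le m_k$. Pittel, Spencer and Wormald~\cite{PSW} found the constant $c_k$ for which $\tau_k\sim c_kn/2$ asymptotically almost surely (a.a.s.). The study of $m_k$ began with Bollob\'as, Kim and Verstra\"ete~\cite{BKV}. They showed that the threshold for a $3$-regular subgraph is strictly above that of the $3$-core, and conjectured the same for every $k\ge4$. Pretti and Weigt~\cite{PW} predicted, by the non-rigorous cavity method, that the two thresholds agree for $k\ge4$. Letzter~\cite{L} proved that the threshold is sharp.

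For large $k$, the upper bound on the threshold average degree was lowered to $c_{k+2}$ by Pra\l at, Verstra\"ete and Wormald~\cite{PVW}, to $c_{k+1}$ by Chan and Molloy~\cite{CM}, and to $c_k+e^{-k/300}$ by Mitsche, Molloy and Pra\l at~\cite{MMP}. The subgraph constructed in~\cite{MMP} omits $e^{-\Theta(k)}n$ vertices of the $k$-core.

Gao~\cite{G} asked how large the $k$-regular subgraphs of $G_{m_k}$ are. She proved that for large $k$ the proportion of the $k$-core that they omit a.a.s.\ lies between two positive constants, both tending to $0$ as $k\to\infty$. Her theorem gives no rates, and it leaves open whether all these subgraphs have nearly the same order.

In this paper we answer this question for large $k$. The omitted proportion is not concentrated. Its possible values fill an interval, and we determine both ends asymptotically. The lower end is the probability $\sigma_k$ that a certain Poisson variable, with mean close to $1$, exceeds $k$. The upper end is $4\log k/k$, and no subgraph of minimum degree $k$ omits substantially more. We construct all these subgraphs inside the first $k$-core, so we also obtain $m_k=\tau_k$ a.a.s.\ for large $k$, as predicted in~\cite{PW}. We do not treat small $k$, and we do not locate a uniformly chosen $k$-regular subgraph within the interval.

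The two ends have different causes. The lower end comes from vertices with more than $k$ neighbours of degree $k$, a form of the obstruction used in~\cite{G}. As in~\cite{MMP}, we prune the core until no vertex of higher degree has more than $0.9k$ neighbours of degree $k$, and then apply Tutte's theorem, which was also the tool in~\cite{PVW,CM}. The pruning in~\cite{MMP} needs a margin above $c_k$. At the birth of the core there is no margin, and the vertices of degree $k$ form a critical random graph. We deal with this by a construction on many scales.

The upper end comes from an entropy calculation, once we know that almost no vertex of degree $k+O(\log k)$ can be omitted. To prove that, we follow a putative subgraph through the stripping process, using the description of this process due to Janson and Luczak~\cite{JL}. The effect of a random deletion on a random core was studied by Sato~\cite{S}. Here the deletions are chosen by an adversary.

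\section{Main Results}

For $x>0$ let $\pi_j(x)=e^{-x}x^j/j!$ and $f_j(x)=\sum_{i\ge j}\pi_i(x)$. Then $c_k=\min_{x>0}x/f_{k-1}(x)$. Let $\mu=\mu_k$ be the minimiser. By~\cite[Lemma 1]{PVW} and~\cite[Lemma 2.5]{G},
\begin{equation}\label{asy}
c_k\ \text{ and }\ \mu\ \text{ are both }\ k+\sqrt{k\log k}+O\big(\sqrt{k/\log k}\big).
\end{equation}
The derivative vanishes at $\mu$, so
\begin{equation}\label{crit}
\mu/c_k=f_{k-1}(\mu)=\mu\pi_{k-2}(\mu)=(k-1)\pi_{k-1}(\mu).
\end{equation}
Define
\[
\nu=\frac{\mu}{k-1},\qquad \sigma_k=f_{k+1}(\nu)=(1+O(1/k))\,e^{-\nu}\frac{\nu^{k+1}}{(k+1)!}.
\]

Throughout, $k$ is large and fixed, and $n\to\infty$. The symbol $o(\cdot)$ refers to $n\to\infty$. We write $o_k(1)$ for a quantity that is arbitrarily small when $k$ is large and $n$ is large in terms of $k$. The constants $c,C>0$, and those in $O(\cdot)$, do not depend on $k$ or $n$, except that terms $O(n^a)$ with $a<1$ may depend on $k$. Rounding is ignored where it is harmless.

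We write $d(Y)$ for the degree sum of a vertex set $Y$, $e(Y)$ for the number of edges inside $Y$, and $e(Y,Y')$ for the number between disjoint sets. In a graph of minimum degree at least $k$, the \emph{slack} of $v$ is $s(v)=d(v)-k$. A vertex is \emph{tight} if its slack is $0$, and \emph{loose} otherwise.

Call a degree sequence $\bd$ on a set $V\subseteq[n]$ \emph{critical} if its sum is even, its terms lie between $k$ and $\log n$, and
\[
\sum_{j\ge k}j\,|n_j-n\pi_j(\mu)|\le n^{0.9},
\]
where $n_j$ is the number of terms equal to $j$. Let $\HH(\bd)$ be the uniformly random simple graph with degree sequence $\bd$. An event holds \emph{with very high probability} (w.v.h.p.) if it fails with probability $O(n^{-2})$, uniformly over critical $\bd$. Our first two theorems concern this model.

\begin{thm}\label{t:small}
Let $\delta>0$, let $k$ be sufficiently large and let $\bd$ be critical. W.v.h.p.\ every subgraph of $\HH(\bd)$ with minimum degree at least $k$ and more than $2n/k$ vertices omits at most $(4+\delta)n\log k/k$ vertices.
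\end{thm}

Call a graph on a subset of $[n]$ \emph{admissible} if it has minimum degree at least $k$, at least $(c_k-\sqrt k)n/2$ edges and at most $2n/k$ tight vertices, and each of its loose vertices has at most $0.9k$ tight neighbours.

\begin{thm}\label{t:prune}
Let $\delta>0$, let $k$ be sufficiently large and let $\bd$ be critical. W.v.h.p.
\begin{enumerate}
\item[(a)] every $k$-regular subgraph of $\HH(\bd)$ omits at least $(1-\delta)\sigma_kn$ vertices;
\item[(b)] for every integer $r$ with $(1+\delta)\sigma_kn\le r\le(4-\delta)n\log k/k$, some admissible subgraph of $\HH(\bd)$ omits exactly $r$ vertices.
\end{enumerate}
\end{thm}

The next two statements turn admissible subgraphs into regular ones, and transfer the results to the graph process.

\begin{thm}\label{t:factor}
Let $k$ be sufficiently large and $p=(c_k+1)/n$. A.a.s.\ every admissible subgraph $\Gamma$ of $\G(n,p)$ with $k|V(\Gamma)|$ even has a $k$-factor.
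\end{thm}

\begin{lemma}\label{l:first}
For large $k$, a property that holds w.v.h.p.\ in $\HH(\bd)$ holds a.a.s.\ for the $k$-core of $G_{\tau_k}$.
\end{lemma}

Together these give our main theorem.

\begin{thm}\label{t:main}
For every $\delta>0$ there is $k_0$ such that the following holds a.a.s.\ for each fixed $k\ge k_0$. We have $m_k=\tau_k$, and if $\C_k$ is the $k$-core of $G_{m_k}$, then
\begin{enumerate}
\item[(a)] every $k$-regular subgraph of $G_{m_k}$ omits at least $(1-\delta)\sigma_kn$ vertices of $\C_k$;
\item[(b)] every non-empty subgraph of $G_{m_k}$ with minimum degree at least $k$, and in particular every $k$-regular subgraph, omits at most $(4+\delta)n\log k/k$ vertices of $\C_k$;
\item[(c)] for every integer $r$ such that $k(|\C_k|-r)$ is even and
\[
(1+\delta)\sigma_kn\le r\le(4-\delta)\frac{\log k}{k}\,n,
\]
some $k$-regular subgraph of $G_{m_k}$ omits exactly $r$ vertices of $\C_k$.
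\end{enumerate}
\end{thm}

Since $|\C_k|=(1-o_k(1))n$, the best constants in Gao's theorem are $(1+o_k(1))\sigma_k$ and $(4+o_k(1))\log k/k$.

Theorems~\ref{t:small}, \ref{t:prune} and~\ref{t:factor} are proved in Sections~\ref{s:small}, \ref{s:prune} and~\ref{s:factor}. The proofs of Lemma~\ref{l:first} and Theorem~\ref{t:main} are in Section~\ref{s:main}.

\section{Proof of Theorem~\ref{t:small}}\label{s:small}

From now on, $L=\log k$ and $N=n/k$. We assume $0<\delta<1$ and allow constants to depend on $\delta$.

We generate $K\sim\HH(\bd)$ by the configuration model: vertex $v$ has $d(v)$ half-edges, and all $M=d(V)$ half-edges are paired uniformly at random. When the sum of the squared degrees is at most a constant times $M$, the result is simple with probability bounded away from zero~\cite{J}. So we may calculate probabilities in the configuration model and assume simplicity in deterministic arguments. We have
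\[
M=n\mu^2/c_k+O(n^{0.9})=(1+O(k^{-1/3}))kn.
\]
For a fixed set $P$ of half-edges and $1\le r\le M/4$, a first moment bound gives
\begin{equation}\label{pairs}
\pr(\text{at least $r$ pairs lie inside }P)\le\Big(\frac{e|P|^2}{rM}\Big)^r.
\end{equation}
By~\eqref{crit}, $\pi_{k-2}(\mu)=1/c_k$. Together with~\eqref{asy}, this yields
\begin{equation}\label{level}
\pi_j(x)=\frac{1+O(k^{-1/3})}{k}\qquad\text{for }|j-k|\le L^2,\ |x-\mu|\le L^2.
\end{equation}
Let $A_j$ be the set of vertices with slack less than $j$. Then $|A_j|=(1+O(k^{-1/3}))\lceil j\rceil N$ for $0<j\le L^2$.

Let $\T$ be the random tree whose root has a Poisson number of children with mean $\mu$, and in which every other vertex independently has degree $j\ge k$ with probability $\pi_{j-1}(\mu)/f_{k-1}(\mu)$. The numbers of children of the root with slack $s=0,1,\dots$ are independent Poisson variables with means $\la_s=c_k\pi_{k+s-1}(\mu)$. These satisfy
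\begin{equation}\label{las}
\la_0=\nu,\qquad \la_s=1+O(k^{-1/3})\ \ (s\le L^2),\qquad \la_s\le2(\mu/k)^s\ \ (s\ge0).
\end{equation}
For any other vertex the distribution is the same, conditioned on having at least $k-1$ children. This event has probability $1-o_k(1)$.

\begin{lemma}\label{l:local}
Let $\psi(v)\in[0,1]$ be a fixed function of the ball of radius $R$ around $v$, where $R$ does not depend on $n$. W.v.h.p.\ $\sum_{v\in V}\psi(v)=n\,\ex\big[\psi(o)1\{d(o)\ge k\}\big]+o(n)$, where $o$ is the root of $\T$.
\end{lemma}

\begin{proof}
The expectation is obtained by exposing the ball. Switching two pairs changes the sum by at most $(\log n)^{O(R)}$, so Azuma's inequality gives the concentration.
\end{proof}

\begin{lemma}\label{l:sparse}
Fix $0<\eta<1$ and let $k$ be large. W.v.h.p.\ every $Y\subseteq A_{L^2}$ with $|Y|\ge\sqrt n$ satisfies
\begin{enumerate}
\item[(a)] $e(Y)\le\sqrt L\,|Y|$, if $|Y|\le L^{1/4}N$;
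\item[(b)] $e(Y)\le(1+\eta/2)|Y|$, if $|Y|\le2e^{-L^{1/5}}N$.
\end{enumerate}
\end{lemma}

\begin{proof}
There are at most $(3L^2/y)^{|Y|}$ sets $Y$ of size $yN$. By~\eqref{pairs}, each has $e(Y)\ge\beta|Y|$ with probability at most $(3y/\beta)^{\beta|Y|}$. In both cases $(3L^2/y)(3y/\beta)^\beta\le1/2$. Now sum over $|Y|\ge\sqrt n$.
\end{proof}

Let $I(x)=x\log x-x+1$. This function decreases from $1$ to $0$ on $[0,1]$, and $\int_0^1I(x)\,dx=1/4$. The constant $4$ in our theorems comes from this integral.

\begin{lemma}\label{l:hits}
Fix $B\subseteq V$ with $N\le|B|\le L^2N$, and put $z=(1-2/\sqrt k)k^2|B|/M$, so that $z=(1+o_k(1))|B|/N$. For fixed $U\subseteq V\setminus B$ and numbers $0\le t_w\le z$,
\[
\pr\big(e(w,B)\le t_w\text{ for all }w\in U\big)\le e^{-n/\sqrt k}+(M+1)\exp\Big(-z\sum_{w\in U}I(t_w/z)\Big).
\]
\end{lemma}

\begin{proof}
Let $P$ contain $k$ half-edges of each vertex of $B$. By~\eqref{pairs}, fewer than $|P|/\sqrt k$ pairs lie inside $P$, except with probability $e^{-n/\sqrt k}$. Condition on these pairs. The partners of the rest of $P$ form a uniform subset of the half-edges outside $P$, of some size $R\ge(1-2/\sqrt k)|P|$.

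Selecting each such half-edge independently with probability $R/(M-|P|)\ge z/k$ produces exactly $R$ of them with probability at least $1/(M+1)$. Under independent selection, the counts at different vertices are independent and dominate ${\rm Bin}(k,z/k)$. Apply Chernoff's bound.
\end{proof}

Call $W\subseteq V$ a \emph{subcore} if $|W|>2N$ and $K[W]$ has minimum degree at least $k$. The main step is the following lemma, whose proof is in Section~\ref{s:growth}.

\begin{lemma}\label{l:growth}
Fix $0<\gamma<1$ and let $k$ be large. W.v.h.p.\ every subcore $W$ has $|W\cap A_{\gamma L}|>e^{-L^{1/5}}N$.
\end{lemma}

We first strengthen its conclusion. Put $T=(4+\delta/2)L$ and $x=\delta L/10$.

\begin{lemma}\label{l:low}
W.v.h.p.\ every subcore $W$ has $|A_T\setminus W|<xN$.
\end{lemma}

\begin{proof}
We use two properties, both of which hold w.v.h.p.

First, for every $B\subseteq A_T$ of size $xN$, at most $L^{1/4}N$ vertices of $A_{x/2}\setminus B$ have fewer than $x/2$ neighbours in $B$. Indeed, there are at most $4^{|A_T|}\le e^{7LN}$ choices for $B$ and a set of $L^{1/4}N$ such vertices. By Lemma~\ref{l:hits}, each choice has probability at most $e^{-n/\sqrt k}+(M+1)\exp(-xL^{1/4}N/9)$.

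Second, put $\Delta=L^{3/4}$. For each $j\in[x/4,x/2]$, at most $e^{-L^{1/3}}N$ vertices of $A_j$ have fewer than $j-\Delta/2$ neighbours in $A_j$. This follows from Lemma~\ref{l:local}. Given the degree of such a root of $\T$, the number of these neighbours is binomial with mean $j+O(1)$, so the deviation has probability at most $e^{-c\sqrt L}$.

Suppose that $|A_T\setminus W|\ge xN$. A vertex $v\in W$ has at most $s(v)$ neighbours outside $W$. Taking $B\subseteq A_T\setminus W$ in the first property, we get $|W\cap A_{x/2}|\le L^{1/4}N$.

Now suppose that $|W\cap A_j|\le yN$, where $x/4\le j\le x/2$ and $e^{-L^{1/5}}\le y\le L^{1/4}$. Extend $W\cap A_j$ to a set $Y\subseteq A_j$ of size $yN$. Apart from the exceptions in the second property, every vertex of $W\cap A_{j-\Delta}$ has at least $\Delta/2$ neighbours in $Y$. By Lemma~\ref{l:sparse}(a),
\[
|W\cap A_{j-\Delta}|\le 4e(Y)/\Delta+e^{-L^{1/3}}N\le yN/10.
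\]
After at most $L^{1/5}$ repetitions, starting from $j=x/2$, the bound falls below $e^{-L^{1/5}}N$. Meanwhile $j$ decreases by at most $L^{0.95}<x/4$. Hence $|W\cap A_{x/4}|\le e^{-L^{1/5}}N$, contrary to Lemma~\ref{l:growth}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:small}]
Suppose that a subcore $W$ omits more than $(4+\delta)LN$ vertices. By Lemma~\ref{l:low}, we may assume that $B'=A_T\setminus W$ has size less than $xN$. Then there is a set $B$ of $TN$ vertices outside $W\cup A_T$. Every $w\in A_T\setminus B'$ has $e(w,B)\le s(w)$.

There are at most $(ek/T)^{TN}2^{|A_T|}\le e^{LTN}$ choices for $(B,B')$. For each, apply Lemma~\ref{l:hits} with $U=\{w\in A_T\setminus B':s(w)\le z\}$ and $t_w=s(w)$. Here $z=(1+o_k(1))T$. By~\eqref{level},
\[
z\sum_{w\in U}I(s(w)/z)\ge\big(\tfrac14-o_k(1)\big)T^2N-z|B'|\ge\Big(1+\frac\delta8-\frac\delta{10}-o_k(1)\Big)LTN.
\]
Also $n/\sqrt k\ge2LTN$. The union bound is therefore exponentially small in $n$.
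\end{proof}

\subsection{Proof of Lemma~\ref{l:growth}}\label{s:growth}

We describe the stripping process in a generality that also covers Lemma~\ref{l:first}. Take a degree sequence on at most $n$ vertices with maximum degree at most $\log n$. Degrees below $k$ are allowed. Suppose that for some $\la\in\{\mu,c_k\}$ and $\theta\le n^{0.9}$,
\begin{equation}\label{typ}
\sum_{j\ge k}j|n_j-n\pi_j(\la)|\le\theta,\qquad|M-n\la^2/c_k|\le\theta.
\end{equation}
A critical sequence satisfies this with $\la=\mu$ and $\theta=n^{0.9}$.

Fix a set $V_0$ of \emph{seeds}. We reveal the pairing one pair at a time. A vertex is \emph{stripped} if it is a seed or has fewer than $k$ unpaired half-edges, and is \emph{alive} otherwise. The \emph{queue} consists of the unpaired half-edges of stripped vertices. In each step, a rule depending on the past chooses a half-edge from the queue, and its partner is revealed. A non-seed vertex of initial degree at least $k$ has exactly $k-1$ unpaired half-edges at the moment it is stripped. Put
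\[
x_i=\la(1-2i/M)^{1/2},\qquad \ell(x)=x\big(x/c_k-f_{k-1}(x)\big).
\]

\begin{lemma}\label{l:strip}
Let $n^{-1/3}\le\xi\le1$ and fix the seeds and the rule. With probability at least $1-n^2\exp(-\xi^2n/k^6)$, the following hold after every step $i$ with $x_i\ge1$.
\begin{enumerate}
\item[(a)] For each $j\ge k$, the number of alive vertices with $j$ unpaired half-edges is $n\pi_j(x_i)+O(\xi n+\theta+|V_0|)$.
\item[(b)] The queue has length between $n\ell(x_i)-O(\xi n+\theta)$ and $n\ell(x_i)+O(\xi n+\theta)+d(V_0)$.
\end{enumerate}
If the sequence is critical, $d(V_0)=o(n)$ and $1\le s\le k$ is fixed, then w.v.h.p.
\begin{enumerate}
\item[(c)] the vertices of slack at least $s$ that are stripped by step $sn/100$ have degree sum at most $3\cdot8^{-s}n+o(n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the construction of~\cite{JL}. Give the half-edges independent uniform marks in $[0,1]$, unseen by the rule. Pair each chosen half-edge with the other unpaired half-edge of largest mark. Let $u_i$ be this mark at step $i$. Given the past, the remaining marks are independent and uniform on $[0,u_i]$, so the pairing has the right distribution. A non-seed vertex is alive exactly when it has at least $k$ marks below $u_i$. In that case these marks are those of its unpaired half-edges.

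We have $-\log u_i=\sum_{j\le i}E_j/(M-2j+1)$, with independent standard exponential variables $E_j$. While $x_i\ge1$, the denominators are at least $n/2k$. Bernstein's inequality gives $|\la u_i-x_i|\le\xi/k$, except with probability $2\exp(-c\xi^2n/k^5)$.

For fixed $u$, let $Y_v$ be the number of marks below $u$ at $v$. By~\eqref{typ} and Poisson thinning, for $j\ge k$ the sums
\[
\sum_v1\{Y_v\ge j\}\quad\text{and}\quad\sum_vY_v1\{Y_v\ge k\}
\]
have expectations within $\theta$ of $nf_j(\la u)$ and $n\la uf_{k-1}(\la u)$. Write the second sum as $\sum Y_v-\sum Y_v1\{Y_v<k\}$. By Hoeffding's inequality, both sums are within $2\xi n$ of their expectations, except with probability $O(\exp(-\xi^2n/k^2))$.

Both sums are monotone in $u$. Evaluating them at $u=\min\{1,(x_i\pm\xi/k)/\la\}$ and taking a union bound over $i$ and $j$ gives (a). It also gives (b), since the total number of unpaired half-edges is $M-2i=nx_i^2/c_k+O(\theta)$.

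For (c), w.v.h.p.\ $u_i\ge1-s/50k$ for $i\le sn/100$. A vertex of slack $t\ge s$ has at least $t$ marks above this value with probability at most $(e(k+t)s/50kt)^t\le9^{-t}$. By~\eqref{las}, $(k+t)\pi_{k+t}(\mu)\le\la_t\le2(1.1)^t$. Summing over $t$ bounds the expected degree sum, and Hoeffding's inequality completes the proof.
\end{proof}

We need some properties of $\ell$. The function $g(x)=\ell(x)/x$ satisfies $g(\mu)=g'(\mu)=0$ and $g''(x)=\pi_{k-2}(x)(1-(k-2)/x)$. So $g$ is concave up to $k-2$ and strictly convex afterwards. Also $g(1)\ge1/2k$, and $g''(x)=(1+o_k(1))\sqrt L\,k^{-3/2}$ for $|x-\mu|\le2L$. It follows that, for some $c'=c'(k)>0$,
\begin{equation}\label{ell}
\begin{gathered}
\ell(x)\ge c'(x-\mu)^2\ \text{ on }[1,c_k],\qquad \ell(x)\ge k^{-2}\ \text{ on }[1,\mu-1],\\
\ell(x)\le\tfrac12k^{-1/3}\ \text{ on }[\mu-2L,\mu].
\end{gathered}
\end{equation}

Return to $K$. Fix $n^{0.99}$ seeds and serve the queue in first-in, first-out order. We observe the first $i^*=\gamma Ln/100$ steps.

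The queue cannot empty in the first $k|V_0|/2$ steps. After these steps, \eqref{ell} gives $n\ell(x_i)\ge c''n^{0.98}$ for some $c''=c''(k)>0$. This exceeds the error in Lemma~\ref{l:strip}(b) with $\xi=n^{-1/3}$. So w.v.h.p.\ the process reaches step $i^*$. By the same lemma and~\eqref{level}, w.v.h.p.\ the following hold until then.
\begin{enumerate}
\item[(G1)] The queue has length at most $b=k^{-1/3}n$. Thus each half-edge is paired within $b$ steps of joining it.
\item[(G2)] The conditional probability that the next partner is at an alive vertex with exactly $k$ unpaired half-edges is at least $(1-o_k(1))/k$. The same holds with $k+1$ in place of $k$.
\end{enumerate}

Let $W$ be a subcore. Let $W_i$ be the set of its vertices stripped by step $i$, and put $w_i=|W_i|$. A \emph{$W$-step} is a step whose chosen half-edge is at a vertex of $W$. If the partner is at an alive vertex $v$, we call the step an \emph{offer} to $v$.

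\begin{lemma}\label{l:start}
W.v.h.p.\ $w_{2n}\ge nk^{-15}$ for every subcore $W$.
\end{lemma}

\begin{proof}
For a fixed set $U$ of size at most $2nk^{-14}$, change the rule after step $2n$ so that it never chooses a half-edge at $U$. At most $k|U|+d(V_0)\le3nk^{-13}$ half-edges of the queue lie at $U$, and $x_{2n}\le\mu-1$. Apply Lemma~\ref{l:strip}(b) with $\xi=k^{-3}$, together with~\eqref{ell}. If the process reaches step $2n$, then it continues until $x_i<1$, except with probability $n^2\exp(-nk^{-12})$. At that point at most $M/\mu^2$ half-edges are unpaired, so fewer than $N$ vertices are alive. There are at most $\exp(nk^{-13})$ sets $U$, so w.v.h.p.\ this holds for all of them.

Suppose that $w_{2n}<nk^{-15}$. Let $U$ consist of $W_{2n}$ and the vertices that have received an offer by step $2n$. Then $|U|\le kw_{2n}+d(V_0)\le2nk^{-14}$.

At step $2n$, every vertex of $W\setminus U$ is alive and none of its edges to $W$ has been revealed. While all these vertices stay alive, the modified rule chooses only half-edges outside $W$. So each of them keeps at least $k$ unrevealed edges, and by induction none is ever stripped. Hence $|W|\le N+|U|\le2N$, a contradiction.
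\end{proof}

Now fix a small constant $\eta=\eta(\gamma)>0$, and suppose that $|W\cap A_{\gamma L}|\le e^{-L^{1/5}}N$. We will show that $w_i$ grows impossibly fast. Let $2n\le i\le i^*$.

Lemma~\ref{l:strip}(c) with $s=\gamma L$ gives $w_i\le2e^{-L^{1/5}}N$. With $s=L^2$, it shows that $d(W_i\setminus A_{L^2})\le\eta w_i/2$, since $w_i\ge nk^{-15}$. By Lemma~\ref{l:sparse}(b),
\begin{equation}\label{eW}
e(W_i)\le(1+\eta)w_i.
\end{equation}
Let $v\in W_i\setminus V_0$ have received $a(v)$ offers. These are exactly the edges from $v$ to $W$ that are revealed by the time $v$ is stripped. Since $v$ has at least $k$ neighbours in $W$, we have $a(v)\ge1$, and at most $a(v)-1$ of its remaining $k-1$ edges leave $W$. Moreover $\sum a(v)\le e(W_i)$. Therefore
\begin{equation}\label{lost}
\parbox{0.8\textwidth}{at most $e(W_i)-w_i+|V_0|+d(V_0)\le2\eta w_i$ of the half-edges that $W_i$ puts into the queue lead outside $W$.}
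\end{equation}
This has three consequences.

First, if $O_i$ is the number of offers to vertices that are stripped by step $i$, then by~\eqref{eW} and~\eqref{lost},
\begin{equation}\label{Oup}
O_i\le(1+3\eta)w_i.
\end{equation}

Second, there are many $W$-steps. By (G1), the at least $(k-1)w_{i-b}$ half-edges put into the queue by $W_{i-b}$ are all paired by step $i$. By~\eqref{eW} and~\eqref{lost}, at most $2w_i$ of them are revealed as partners instead of being chosen. Call $i\in[3n,i^*]$ \emph{calm} if $w_i\le(1+\eta)w_{i-b}$. At a calm $i$, there have been at least $(1-2\eta)kw_i$ $W$-steps. Any $n$ consecutive steps in $[3n,i^*]$ include a calm one, because $(1+\eta)^{\lfloor n/b\rfloor}>k^{15}$.

Third, $W_i$ has a short description. Call a non-seed vertex a \emph{candidate} if it has received an offer by the time it is stripped, and number the candidates in the order in which they are stripped. Every non-seed vertex of $W_i$ is a candidate. By~\eqref{lost}, at most $2\eta w_i$ of the candidates up to step $i$ lie outside $W$, so there are at most $2w_i$ candidates in all. The set $W\cap V_0$ and the indices of the candidates outside $W$ thus determine $W_j$ for all $j\le i$, as the process unfolds. Given $w_i=w$, the number of such descriptions is at most
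\begin{equation}\label{descr}
2^{|V_0|}\sum_{r\le2\eta w}\binom{2w}{r}\le\exp(\eta^{2/3}w).
\end{equation}

Fix $i$, a value $w\ge nk^{-15}$ and a description. Whether a step is a $W$-step according to this description is now determined before its partner is revealed. Stop if (G2) fails, and consider the first $(1-2\eta)kw$ $W$-steps, on the event that they occur by step $i$. Chernoff's bound gives the following.
\begin{enumerate}
\item[(i)] At least $(1-\eta^{1/4})w$ of them are offers to vertices with exactly $k$ unpaired half-edges, except with probability $\exp(-\eta^{1/2}w/3)$. These vertices are stripped at once.
\item[(ii)] At least $w/3$ of them are offers to vertices with exactly $k+1$ unpaired half-edges, except with probability $e^{-c_0w}$. Here $c_0>0$ is absolute.
\end{enumerate}
The recipients in (ii) are distinct. Let $Z$ be the set of them, and condition on the first $i$ steps. Each vertex of $Z$ is now either stripped or has exactly $k$ unpaired half-edges. While fewer than $|Z|/4$ of them are stripped, each step strips another with probability at least $0.7|Z|/n$. Hence, after decreasing $c_0$ if necessary,
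\begin{enumerate}
\item[(iii)] if the process reaches step $i+n$, then at least $w/12$ vertices of $Z$ are stripped by then, except with probability $e^{-c_0w}$.
\end{enumerate}
For small $\eta$, these probabilities remain exponentially small in $n$ after multiplication by~\eqref{descr} and summation over $i$ and $w$. So w.v.h.p.\ (i)--(iii) hold at every calm step, for every $W$ under consideration.

Let $i'$ and $i\ge i'+n$ be calm. The offers in (i) at $i$ are different from those in (iii) at $i'$. By~\eqref{Oup},
\[
(1+3\eta)w_i\ge O_i\ge(1-\eta^{1/4})w_i+w_{i'}/12,\qquad\text{so}\qquad w_i\ge\frac{w_{i'}}{24\eta^{1/4}}.
\]
We can choose at least $\gamma L/400+1$ calm steps that are at least $n$ apart. Take $\eta$ so small that $(24\eta^{1/4})^{-\gamma/400}\ge e^{16}$. Then $w_{i^*}\ge k^{16}\cdot nk^{-15}>n$. This contradiction proves Lemma~\ref{l:growth}.\qed

\section{Proof of Theorem~\ref{t:prune}}\label{s:prune}

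We keep the notation $K$, $L$, $N$ and $\T$. Every set $Y\subseteq V$ with $|Y|\le y\le n$ satisfies
\begin{equation}\label{vol}
d(Y)\le20y\big(k+\log(n/y)\big).
\end{equation}
For $y\le n^{0.9}$ this follows from the bound on the maximum degree. For larger $y$, put $t=10k+\log(n/y)$. Then $\sum_{j>t}j\pi_j(\mu)\le e^{10k-t}=y/n$, so $d(Y)\le ty+y+n^{0.9}$.

Call a loose vertex \emph{crowded} if it has at least $0.8k$ tight neighbours, and let $X^0$ be the set of crowded vertices. Put $S=k^{144}$. Two crowded vertices are \emph{linked} if they are joined by a path of length at most $3S$ with at most three loose internal vertices. A crowded vertex is \emph{lonely} if it is linked to no other and its ball of radius $3S$ is a tree.

\begin{lemma}\label{l:crowded}
W.v.h.p.\ the following hold.
\begin{enumerate}
\item[(a)] $|X^0|\le k^{-0.75k}n$, and at most $k^{-1.5k}n$ crowded vertices are not lonely.
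\item[(b)] There is a set $X\supseteq X^0$ of loose vertices with $|X\setminus X^0|\le k^{-1.3k}n$, such that every loose vertex outside $X$ has fewer than $k/20$ neighbours in $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
The number of tight children of the root of $\T$ is Poisson with mean $\nu$. So the root is crowded with probability at most $k^{-(0.8+o_k(1))k}$.

Next we bound the expected number of linking paths from the root. There are at most $(3S)^4$ choices for the length and for the positions of the loose internal vertices. By~\eqref{crit}, a tight vertex other than the root has on average exactly one tight child. So steps between tight vertices contribute a factor $1$. There are at most eight other steps, each contributing at most $2k$. Each end must have at least $0.8k-1$ tight neighbours off the path, which contributes $k^{-(0.8+o_k(1))k}$ for each end. The total is $k^{-(1.6+o_k(1))k}$, and (a) follows from Lemma~\ref{l:local}.

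For (b), start from $X^0$ and repeatedly add a loose vertex with at least $k/20$ neighbours in the current set. A vertex with two crowded neighbours is adjacent to a linked vertex. By (a) and~\eqref{vol}, there are at most $k^{-1.4k}n$ such vertices. Every other added vertex has at least $k/20-1$ neighbours among those added earlier.

So if $y=k^{-1.3k}n$ vertices are added, they span at least $ky/25$ edges. Any set of size $y$ has degree sum at most $k^2y$. By~\eqref{pairs}, the expected number of sets of size $y$ spanning so many edges is at most $(en/y)^y(Ck^2y/n)^{ky/25}$, which is exponentially small.
\end{proof}

The next lemma deals with all the crowded vertices at asymptotically minimum cost. We prove it in Section~\ref{s:repair}.

\begin{lemma}\label{l:repair}
W.v.h.p.\ $K$ has a subgraph $\Gamma_0$ of minimum degree at least $k$ with the following properties. It omits at most $(1+o_k(1))\sigma_kn$ vertices. At most $k^{-0.6k}n$ vertices of $K$ lose an edge in passing to $\Gamma_0$. Each loose vertex of $\Gamma_0$ has at most $0.9k$ neighbours that are tight in $\Gamma_0$.
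\end{lemma}

We also need a large set of vertices that can be deleted without creating tight vertices.

\begin{lemma}\label{l:free}
W.v.h.p.\ there is $D\subseteq V$ with $|D|\ge(4-2\delta/3)LN$ such that every $w\in V$ has at most $\max\{s(w)-1,0\}$ neighbours in $D$.
\end{lemma}

\begin{proof}
Put $q=\lceil100/\delta\rceil$, $\Lambda=\lfloor(4-\delta/2)L/q\rfloor$ and $T=q\Lambda$. For $0\le j<q$, let \emph{block} $j$ consist of the vertices with slack in $[j\Lambda,(j+1)\Lambda)$. Put $y_j=\lfloor(j-1)_+\Lambda/q\rfloor$. Call a vertex \emph{eligible} if, for each $j$, it has at most $y_j$ neighbours in block $j$. In particular, it has none in blocks $0$ and $1$.

For the root of $\T$, the numbers of neighbours in the blocks are independent Poisson variables $P_j$ with means $\Lambda_j=(1+o_k(1))\Lambda$. By Stirling's formula, the root is eligible with probability
\begin{align*}
p_0=\prod_j\pr(P_j\le y_j)&\ge\exp\Big(-(1+o_k(1))\Lambda\sum_jI\big((j-1)_+/q\big)\Big)\\
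&\ge\exp\Big(-(1+o_k(1))T\big(\tfrac14+\tfrac2q\big)\Big)\ge k^{-1+\delta/25}.
\end{align*}
Select each eligible vertex independently with probability $(T-\Lambda)/(kp_0)\le1$. Call $w$ \emph{overloaded} if it has more than $\max\{s(w)-1,0\}$ selected neighbours. Let $D$ consist of the selected vertices with no overloaded neighbour. Then $D$ has the required degree property.

To estimate $|D|$, condition on the root of $\T$ being selected. With probability $1-o_k(1)$ it has at least $k$ children of slack at least $T$. Let $w$ be a child of slack $s$, so that $s\ge2\Lambda$. Its $k+s-1$ children are selected independently.

Suppose first that $w$ is in block $j$. Since $\pr(P_j\le y_j-1)\le(y_j/\Lambda_j)\pr(P_j\le y_j)$, each child of $w$ is selected with probability at most
\[
(1+o_k(1))\frac{y_j}{\Lambda}\cdot\frac{T-\Lambda}{k}\le(1+o_k(1))\frac{(j-1)\Lambda}{k}.
\]
If instead $s\ge T$, the probability is at most $(1+o_k(1))(T-\Lambda)/k$. In either case, the expected number of selected children of $w$ is at most $(1-1/2q)(s-1)$. By Chernoff's bound, $w$ is overloaded with probability at most $e^{-cs}$.

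Conditioning on eligibility does not increase the expected number of children of any given slack. So by~\eqref{las}, the expected number of overloaded children of the root is at most $\sum_{s\ge2\Lambda}\la_se^{-cs}=o_k(1)$.

Apply Lemma~\ref{l:local} with $\psi(v)=\pr(v\in D\mid K)$. W.v.h.p.\ the expectation of $|D|$ given $K$ is $(1-o_k(1))(T-\Lambda)N\ge(4-2\delta/3)LN$. Some outcome of the selection is at least this large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:prune}]
By Lemmas~\ref{l:local} and~\ref{l:crowded}(a), w.v.h.p.\ at least $(1-\delta)\sigma_kn$ lonely vertices have more than $k$ tight neighbours. Their neighbourhoods are pairwise disjoint. A $k$-regular subgraph that contains a tight vertex contains all its edges. It must therefore omit a tight neighbour of each of these lonely vertices. This proves (a).

For (b), take $\Gamma_0$ and $D$ as above. Remove from $D$ every vertex that loses an edge in passing to $\Gamma_0$, or is adjacent to one that does. By~\eqref{vol}, at least $(4-\delta)LN$ vertices remain. If $\Gamma_0$ omits $r_0$ vertices, delete $r-r_0$ of the remaining vertices of $D$ from $\Gamma_0$, and call the result $\Gamma$.

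In this deletion, no tight vertex loses an edge and every loose vertex stays loose. So $\Gamma$ has minimum degree at least $k$, has at most $n_k+k^{-0.6k}n\le2N$ tight vertices, and inherits the bound $0.9k$. By~\eqref{vol} and~\eqref{asy},
\[
e(\Gamma)\ge M/2-O(Ln)\ge(c_k-\sqrt k)n/2.
\]
Thus $\Gamma$ is admissible.
\end{proof}

\subsection{Proof of Lemma~\ref{l:repair}}\label{s:repair}

We will make every vertex of $X$ tight by deleting some of its edges. Deleting an edge to a tight vertex forces us to delete a whole component of tight vertices. The following search records the effect.

Let $h$ be a half-edge at a loose vertex, and let $t\ge1$. The \emph{search from $h$ with cap $t$} has two phases.
\begin{enumerate}
\item[1.] Follow $h$. On first entering a tight vertex, go on to follow its other $k-1$ half-edges, in breadth-first order. The phase is \emph{cut off} as soon as $t$ tight vertices have been entered. Let $Q(h)$ be the set of tight vertices entered. The loose vertices entered are said to be \emph{hit}.
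\item[2.] For each hit vertex that has degree $k+1$ and lies outside $X$, follow its other $k$ half-edges, and go no further.
\end{enumerate}
Let $B_t(h)$ be the set of all vertices entered. It increases with $t$, and the search takes at most $2k^2t$ steps. The search is \emph{proper} if it is not cut off and enters no vertex twice.

For $i\ge1$ put
\[
\rho_i=2^{1-i}k^{-0.7k},\qquad a_i=\rho_in,\qquad S_i=\rho_i^{-120/k}.
\]
Given sets $X\supseteq X_i\supseteq X_{i+1}\supseteq\cdots$, call a half-edge $h$ at $X_i$ \emph{$i$-bad} if at least one of the following holds:
\begin{enumerate}
\item[(B1)] the search from $h$ with cap $S_i$ is not proper;
\item[(B2)] $B_{S_i}(h)$ meets $X_i$;
\item[(B3)] $B_{S_i}(h)$ meets $B_{S_j}(h')$, for some $j\ge i$ and some half-edge $h'\ne h$ at $X_j$.
\end{enumerate}
Enlarging the sets $X_j$ within $X$ preserves badness.

If $|X_j|\le2a_j$ for all $j\ge i$, then by~\eqref{vol}, $d(X_j)\le80a_j\log(1/\rho_j)$. So the searches from all half-edges at $X_j$ with cap $S_j$, over all $j\ge i$, take a total of at most
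\begin{equation}\label{steps}
\sum_{j\ge i}160k^2a_j\log(1/\rho_j)\rho_j^{-120/k}\le\sum_{j\ge i}\rho_j^{0.95}n\le\rho_i^{0.9}n
\end{equation}
steps.

\begin{lemma}\label{l:bad}
W.v.h.p.\ the following holds for every $i$ with $a_i\ge1$, and all sets of loose vertices $X\supseteq X_i\supseteq X_{i+1}\supseteq\cdots$ with $|X_j|\le2a_j$ for $j\ge i$. Fewer than $ka_i/2$ half-edges at $X_i$ are $i$-bad.
\end{lemma}

\begin{proof}
Replacing $X$ by $X_i$ only extends the second phases, so we may assume that $X=X_i$. Write $\rho=\rho_i$ and $a=a_i$. The number of families $(X_j)_{j\ge i}$ is at most
\[
\prod_{j\ge i:\ a_j\ge1/2}(en/2a_j)^{2a_j}\le\rho^{-5a}.
\]
Fix one. Perform the searches from the half-edges at $X_i$ one after another, revealing pairs as needed. At a vertex of $X_j\setminus X_{j+1}$, use the cap $S_j$. By~\eqref{steps}, at most $\rho^{0.9}n$ pairs are revealed.

Call a newly revealed pair a \emph{collision} if the partner lies at $X_i$ or at a vertex entered before. By~\eqref{vol}, each new pair is a collision with conditional probability at most $\rho^{0.8}$. The probability of at least $ka/8$ collisions is therefore at most
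\[
\Big(\frac{e\rho^{0.9}n\cdot\rho^{0.8}}{ka/8}\Big)^{ka/8}\le\rho^{0.7ka/8}.
\]

In the revealed graph, split each vertex of $X_i$ into its half-edges, and call these \emph{roots}. Call a component \emph{clean} if it is a tree with exactly one root. Initially all components are clean. Only a collision can spoil a clean component, and it spoils at most two. No search passes through a vertex of $X_i$. So a root in a clean component is $i$-bad only if its search enters at least $S_i$ tight vertices, by newly revealed pairs and without a collision.

By~\eqref{crit}, each new pair enters a new tight vertex with conditional probability at most
\[
\frac{kn_k}{M-2\rho^{0.9}n-1}\le\frac{1+n^{-0.05}+\rho^{0.8}}{k-1}\le\frac{1+1/S_i}{k-1},
\]
where we used $\rho\ge1/n$. A Galton--Watson tree with offspring distribution ${\rm Bin}(k-1,1/(k-1))$ has exactly $j$ vertices with probability
\[
\frac1j\,\pr\Big({\rm Bin}\big(j(k-1),\tfrac1{k-1}\big)=j-1\Big)=O(j^{-3/2}).
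\]
Multiplying the success probability by $1+1/S_i$ increases the probability of any sequence of trials with at most $S_i+1$ successes by at most a constant factor. Hence, given the earlier searches, each search enters $S_i$ tight vertices in this way with probability at most $CS_i^{-1/2}$.

Put $y=\log(1/\rho)/k\ge0.7L$, so that $S_i^{-1/2}=e^{-60y}$ and $d(X_i)\le80kay$. The probability that at least $ka/4$ searches do so is at most
\[
\big(Cye^{-60y}\big)^{ka/4}\le e^{-12kay}=\rho^{12a}.
\]
If neither of these two events occurs, fewer than $2\cdot ka/8+ka/4=ka/2$ roots are $i$-bad. The union bound over families gives $2\rho^{7a}\le2n^{-7}$, and there are $O(\log n)$ values of $i$.
\end{proof}

\noindent{\bf Assigning levels.} Let $X$ be as in Lemma~\ref{l:crowded}, so $|X|\le a_1$. Give every vertex of $X$ level $1$, and let $X_j$ denote the current set of vertices of level at least $j$. Whenever a vertex of level $i$ has more than $k$ half-edges that are $i$-bad, raise it to level $i+1$.

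We claim that $|X_j|\le a_j$ for all $j$ at all times. Consider the first failure, say $|X_{i+1}|>a_{i+1}$. Then $a_i\ge1$, and $|X_j|\le2a_j$ for all $j$. Every vertex of $X_{i+1}$ still has more than $k$ half-edges that are $i$-bad. This gives more than $ka_{i+1}=ka_i/2$ of them, contrary to Lemma~\ref{l:bad}.

So the procedure terminates. At a vertex $v$ of final level $i$, call a half-edge \emph{good} if it is not $i$-bad, and write $B(h)=B_{S_i}(h)$. The vertex $v$ has at least $s(v)$ good half-edges. By (B3), the sets $B(h)$ for good half-edges $h$ are pairwise disjoint.

\medskip\noindent{\bf Constructing $\Gamma_0$.} Process the vertices of $X$ in order of non-increasing level. When $v$ is processed, \emph{use} $s(v)-1$ of its good half-edges if $v$ was hit by the search from an already used half-edge, and $s(v)$ of them otherwise. Choose those with the smallest $|Q(h)|$. Using $h$ means deleting its edge and all vertices of $Q(h)$.

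The search from a used half-edge $h$ at $v$ is proper and avoids $v$. So $Q(h)$ is empty or is a whole component of the subgraph induced by the tight vertices. The vertex $v$ and each hit vertex lose exactly one edge, and no other remaining vertex loses any. By disjointness, each vertex is hit at most once in total.

By (B2), a vertex $v\in X$ can be hit only from a higher level, and so only before it is processed. In that case, its half-edge on the lost edge is bad by (B2) or (B3), and is not used again. It follows that the resulting graph $\Gamma_0$ has minimum degree at least $k$, and that all vertices of $X$ are tight in it. By~\eqref{steps}, at most $a_1+\rho_1^{0.9}n\le k^{-0.6k}n$ vertices lose an edge.

Let $u$ be loose in $\Gamma_0$, so $u\notin X$. It has fewer than $0.8k$ neighbours that are tight in $K$, and fewer than $k/20$ neighbours in $X$. Any other tight neighbour of $u$ in $\Gamma_0$ is a hit vertex of degree $k+1$ outside $X$. The corresponding search enters $u$ from this neighbour in its second phase. The used searches enter $u$ at most once in total. So $u$ has at most $0.85k+1\le0.9k$ tight neighbours in $\Gamma_0$.

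\medskip\noindent{\bf Counting the deleted vertices.} Call level $i$ \emph{low} if $\rho_i\ge k^{-1.2k}$, which means that $S_i\le S$. Let $Z$ consist of the vertices in $X\setminus X^0$, the vertices whose level is not low, and the sets $B(h)$ for all half-edges $h$ at either kind of vertex. By~\eqref{vol} and~\eqref{steps}, $|Z|\le k^{-1.05k}n$.

For lonely $v$, let $B^*(v)$ be the union of $\{v\}$ and the sets $B_S(h)$ for $h$ at $v$. If $B^*(v)$ contained another crowded vertex $v'$, or met $B_S(h')$ for some $h'$ at $v'$, then $v$ and $v'$ would be linked. In particular, the sets $B^*(v)$ are pairwise disjoint.

Let $j(v)$ be the number of tight neighbours of $v$. Call a lonely vertex $v$ \emph{ordinary} if $B^*(v)\cap Z=\emptyset$, $j(v)\le1.1k$, and at least $j(v)-k$ of its tight neighbours have no tight neighbour. An ordinary vertex has low level and is never hit. All its half-edges with $|Q(h)|\le1$ are good. Exactly $k+s(v)-j(v)$ of them have $Q(h)=\emptyset$, and at least $j(v)-k$ have $|Q(h)|=1$. So processing $v$ deletes $(j(v)-k)_+$ vertices. By Lemma~\ref{l:local}, the total over ordinary vertices is at most
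\[
n\sum_{k<j\le1.1k}(j-k)\pi_j(\nu)+o(n)\le(1+o_k(1))\sigma_kn.
\]

In $\T$, each tight child of the root independently has no tight child with probability $(1-\frac1{k-1})^{k-1}\ge1/3$. If the root has $j$ tight children, with $k<j\le1.1k$, then fewer than $j-k$ of them have this property with probability at most $e^{-ck}$. By Lemmas~\ref{l:local} and~\ref{l:crowded}, the number of vertices of $X$ that are not ordinary is at most
\[
k^{-1.5k}n+2|Z|+k^{-1.05k}n+e^{-ck}\sigma_kn+o(n)\le2e^{-ck}\sigma_kn,
\]
since $\sigma_k=k^{-(1+o_k(1))k}$. By~\eqref{vol}, those of low level cause at most $Sk^3e^{-ck}\sigma_kn$ deletions. Those of other levels cause at most $|Z|$. Both amounts are $o_k(1)\sigma_kn$, which proves Lemma~\ref{l:repair}.\qed

\section{Proof of Theorem~\ref{t:factor}}\label{s:factor}

Let $G\sim\G(n,p)$ with $p=(c_k+1)/n\le2k/n$.

\begin{lemma}\label{l:Gnp}
There is an absolute constant $0<\eps<1/2$ such that, for large $k$, a.a.s.\ the following hold in $G$.
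\begin{enumerate}
\item[(a)] There are no disjoint sets $Z\ne\emptyset$ and $T$ with $|Z|+|T|\le\eps n$ and $e(Z)+e(Z,T)\ge\max\{k|Z|/100,\,2|T|\}$.
\item[(b)] $\big|e(A,B)-p|A||B|\big|\le5\sqrt k\,n$ for all disjoint $A$ and $B$.
\item[(c)] $\sum_v|d_G(v)-pn|\le2\sqrt k\,n$ and $e(G)=pn^2/2+o(n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), let $y=|Z|+|T|$ and let $r$ be the maximum in the statement. Then $r\ge\frac15\cdot\frac{k|Z|}{100}+\frac45\cdot2|T|\ge1.6y$. A given pair $(Z,T)$ has $r$ such edges with probability at most $(e|Z|yp/r)^r\le(600y/n)^{1.6y}$. There are at most $(2en/y)^y$ pairs. For small $\eps$, the sum over $1\le y\le\eps n$ is $o(1)$.

Part (b) follows from Chernoff's bound and a union bound over $3^n$ pairs. Part (c) follows from Chebyshev's inequality, since $\ex|d_G(v)-pn|\le\sqrt{pn}+o(1)$.
\end{proof}

Assume these properties, and let $\Gamma\subseteq G$ be admissible with $k|V(\Gamma)|$ even. Slack, tightness and edge counts now refer to $\Gamma$. We have $e(G)-e(\Gamma)\le\sqrt k\,n$. Put $d_\Gamma(v)=0$ outside $\Gamma$. By (c), $\sum_{v\in[n]}|d_\Gamma(v)-pn|\le4\sqrt k\,n$. Hence, by~\eqref{asy},
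\begin{equation}\label{slack}
\text{all but $o_k(1)n$ vertices of $[n]$ lie in $\Gamma$ and have slack at least }\tfrac12\sqrt{kL}.
\end{equation}

Let $\Gamma'$ be the subgraph induced by the loose vertices. For loose $v$, let $\phi(v)$ be $k$ minus the number of its tight neighbours. Then $\phi(v)\ge k/10$ and $d_{\Gamma'}(v)=\phi(v)+s(v)$. The sum of $\phi$ has the parity of $k|V(\Gamma)|$, so it is even. It suffices to find a spanning subgraph of $\Gamma'$ with degrees $\phi(v)$, since we can then add all edges at tight vertices.

By Tutte's theorem~\cite{T}, such a subgraph exists if and only if, for all disjoint $S,T\subseteq V(\Gamma')$,
\[
F(S,T):=\phi(S)+s(T)-e(S,T)-q(S,T)\ge0.
\]
Here $\phi(S)$ and $s(T)$ denote sums, and $q(S,T)$ counts the components $J$ of $\Gamma'-S-T$ with $\phi(J)+e(J,T)$ odd. Moreover, $F(S,T)$ has the parity of the sum of $\phi$, so it is even.

Suppose that $F(S,T)\le-2$, and take $T$ minimal with this property. Let $R$ be the union of all components of $\Gamma'-S-T$ except one largest, and put $Z=S\cup R$. Since $q(S,T)\le|R|+1$,
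\begin{equation}\label{viol}
e(S,T)+|R|>\phi(S)+s(T).
\end{equation}
Removing a vertex $t$ from $T$ decreases $q$ by at most $1+e(t,R)$. By minimality,
\[
0\le F(S,T\setminus\{t\})\le-2-s(t)+e(t,S)+1+e(t,R).
\]
So every $t\in T$ has at least $s(t)+1\ge2$ neighbours in $Z$. Together with~\eqref{viol}, this shows that $Z\ne\emptyset$.

Each vertex of $R$ has at least $k/10+1$ neighbours in $Z\cup T$. Adding this to~\eqref{viol} gives $2e(Z)+e(Z,T)\ge k|Z|/10$. By Lemma~\ref{l:Gnp}(a), $|Z|+|T|>\eps n$.

There are at most $2n/k$ tight vertices, so $\phi(S)\ge k|S|-2n$. By~\eqref{viol} and Lemma~\ref{l:Gnp}(b),
\begin{equation}\label{large}
k|S|+s(T)-3n\le e(S,T)\le p|S||T|+5\sqrt k\,n.
\end{equation}

\emph{Case 1: $|T|<\eps n/3$.} Then~\eqref{large} gives $|S|=O(n/\sqrt k)$, so $|R|\ge\eps n/2$. By~\eqref{slack}, $\Gamma'-S-T$ has at least $n/2$ vertices. Its components can therefore be divided into two groups, each with at least $\eps n/4$ vertices. By Lemma~\ref{l:Gnp}(b), $G$ has at least $ckn$ edges between the groups. None is in $\Gamma$, contradicting $e(G)-e(\Gamma)\le\sqrt k\,n$.

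\emph{Case 2: $|T|\ge\eps n/3$.} By~\eqref{slack}, $s(T)\ge\eps n\sqrt{kL}/10$. So~\eqref{large} gives $k|S|<p|S||T|$, whence $|T|=(1-o_k(1))n$ and $|S|=o_k(1)n$. Now~\eqref{slack} gives $s(T)\ge n\sqrt{kL}/3$. Since $e(S,T)\le k|S|+s(S)$, the first inequality in~\eqref{large} yields $s(S)\ge s(T)-3n$. But by Lemma~\ref{l:Gnp}(c),
\[
s(S)\le|S|(pn-k)+2\sqrt k\,n=o_k(1)\,n\sqrt{kL}.
\]
This contradiction completes the proof.\qed

\section{Proofs of Lemma~\ref{l:first} and Theorem~\ref{t:main}}\label{s:main}

Put $m_\pm=(c_k\pm n^{-1/3})n/2$. By~\cite{PSW} (see also~\cite[Theorem 2.3]{G}), a.a.s.\ $m_-<\tau_k\le m_+$. Couple the process with $G\sim\G(n,(c_k+1)/n)$ so that a.a.s.\ $G_{m_+}\subseteq G$. By Lemma~\ref{l:Gnp}(a) with $T=\emptyset$, a.a.s.
\begin{equation}\label{nosmall}
\text{every non-empty subgraph of $G_{m_+}$ with minimum degree at least $k$ has more than $\eps n$ vertices.}
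\end{equation}

\begin{proof}[Proof of Lemma~\ref{l:first}]
A.a.s.\ $G_{m_+}$ has maximum degree at most $\log n$. By Chebyshev's inequality, a.a.s.\ $G_{m_-}$ has $n\pi_j(c_k)+O(n^{2/3})$ vertices of degree $j$ for every $j\le\log n$. Only $O(n^{2/3})$ edges are added between $m_-$ and $m_+$. So a.a.s.\ the degree sequences of all $G_m$ with $m_-\le m\le m_+$ satisfy~\eqref{typ} with $\la=c_k$ and $\theta=n^{0.7}$.

Fix such an $m$ and condition on such a degree sequence. Run the stripping process with no seeds, so that it stops at the $k$-core. Apply Lemma~\ref{l:strip} with $\xi=n^{-1/3}$. The failure probability is small enough for a union bound over $m$.

If the process reaches $x_i<1$, then the core has at most $n/k$ vertices, and it is empty by~\eqref{nosmall}. Otherwise the process stops at a step with $n\ell(x_i)=O(n^{0.7})$. By~\eqref{ell}, $|x_i-\mu|=O(n^{-0.15})$. The core then has $n\pi_j(\mu)+O(n^{0.85})$ vertices of each degree $j\ge k$, so its degree sequence is critical. In particular, the core of $G_{\tau_k}$ a.a.s.\ has a critical degree sequence.

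For a fixed $m$, condition on the vertex set and the degree sequence $\bd$ of the core of $G_m$. The core is then distributed as $\HH(\bd)$, because replacing it by another graph with the same degrees leaves the rest of $G_m$ outside the core (see~\cite{CW}). So the probability that the core has a critical degree sequence and fails the given property is $O(n^{-2})$. A union bound over the $O(n^{2/3})$ values of $m\in[m_-,m_+]$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Lemma~\ref{l:first}, the conclusions of Theorems~\ref{t:small} and~\ref{t:prune} hold a.a.s.\ for the $k$-core $\C$ of $G_{\tau_k}$, and a.a.s.\ $\C\subseteq G$. For every $r$ as in (c), Theorem~\ref{t:prune}(b) gives an admissible subgraph of $\C$ that omits exactly $r$ vertices. By Theorem~\ref{t:factor}, it has a $k$-factor. Hence $m_k=\tau_k$ and $\C_k=\C$, and (c) holds.

Every subgraph of $G_{m_k}$ with minimum degree at least $k$ lies in $\C_k$. So (a) follows from Theorem~\ref{t:prune}(a). By~\eqref{nosmall}, every non-empty such subgraph has more than $\eps n>2n/k$ vertices. So (b) follows from Theorem~\ref{t:small}.
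\end{proof}

\end{document}
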